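# The Clemens Conjecture with Polynomial Coefficients

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Clemens conjecture concerns the solutions in $\mathbf C[t]$ of a general quintic equation with constant coefficients. We prove its analogue for Calabi–Yau hypersurfaces of every dimension $n\ge2$ whose coefficients are very general polynomials of any degree $\delta\ge1$. Every solution is unobstructed, so the solutions of each degree form a smooth scheme of the expected dimension $n-\delta$. For $\delta=n$ they are finite in number and rigid. We count them by a closed hypergeometric formula whenever the rational curves of at most that degree on a general fiber sweep out no divisor. For the quintic this is unconditional through degree 11. The proof rests on a positivity theorem for invariant subvarieties of the universal hypersurface, which combines Mori theory with the representation theory of the general linear group. The original conjecture, the case $\delta=0$, is not proved here.

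**Contents**

1. Introduction
   - 1.1. The twisted linear sigma model
   - 1.2. Enumerative problems and the Clemens conjecture
2. Invariant Subvarieties
   - 2.1. Preliminaries and notations
   - 2.2. The defect
   - 2.3. Invariant Fano subvarieties
   - 2.4. Young diagrams with few rows
   - 2.5. The positivity theorem
3. Applications
   - 3.1. Unobstructedness
   - 3.2. The mirror formula
   - 3.3. Two examples
   - 3.4. Concluding remarks

## 1. Introduction

### 1.1. The twisted linear sigma model

Section 2 studies the subvarieties of the universal Calabi–Yau hypersurface which are invariant under linear changes of coordinates. Section 3 applies the result to the deformation theory and the enumeration of rational curves. We begin with an outline.

Fix $n\ge2$ and put $l=n+2$. Consider
$$F(t,x)=F_0(x)+tF_1(x)+\cdots+t^\delta F_\delta(x),$$
where the $F_i$ are complex forms of degree $l$ in $x_0,\dots,x_{l-1}$. It defines a hypersurface $Y\subset\mathbf P^1\times\mathbf P^{n+1}$ of bidegree $(\delta,l)$, fibered over $\mathbf P^1$ in Calabi–Yau $n$-folds. Let $\mathrm{Sec}_d(F)$ be the scheme of maps $x:\mathbf P^1\to\mathbf P^{n+1}$ of degree $d$ such that $F(t,x(t))=0$. We call these maps *sections*.

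The scheme $\mathrm{Sec}_d(F)$ is cut out by $ld+\delta+1$ equations in an open subset of the linear sigma model $\mathbf P^{ld+n+1}$ of [LLY]. Its expected dimension is therefore $n-\delta$, for every $d$. The number of equations grows with $d$, while $F$ has a fixed number of coefficients. So Bertini's theorem says nothing for large $d$, exactly as in the Clemens conjecture.

Let $P$ be the projective space of forms of degree $l$, with hyperplane class $H$. Let $\mathcal X\to P$ be the universal hypersurface. A section is a rational curve in $\mathcal X$ lying over a rational curve of degree $\delta$ in $P$. If obstructed sections exist for general $F$, they sweep out a proper $GL_l$-invariant subvariety $Z\subset\mathcal X$. Let $W\to P$ be the base of its relative maximal rationally connected (MRC) fibration. A dimension count shows that $K_{W/P}-nH$ is not pseudo-effective. We exclude this in three steps.

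1. (Contraction) Mori theory produces, inside a model of $W$, a Fano variety $T$ of very large index. It is finite over $P$ and stable under a large subgroup of $GL_l$.
2. (Young diagrams) The section ring of $T$ has a presentation in degrees less than $l$. In these degrees the coordinate ring of $P$ contains no Young diagram with $l$ rows. This forces $T$ to be a cover of $P$ generated by invariants.
3. (Specialization) There is a form over $\mathbf C(t)$ which has no zero and on which all invariants of low degree vanish. It lifts to $T$, and from there to $Z$, which is absurd.

The degree $d$ plays no role in these steps.

### 1.2. Enumerative problems and the Clemens conjecture

The formula of Candelas–de la Ossa–Green–Parkes [CDGP], proved by Givental [Gi] and Lian–Liu–Yau [LLY], computes virtual numbers of rational curves on the quintic. To count actual curves one must first know that they are finite in number. Clemens [Cl2] conjectured this for the general quintic. It was established through degree 11 by Katz [Ka], Johnsen–Kleiman [JK] and Cotterill [Co]. Even granting finiteness, the virtual numbers need corrections for covers of nodal curves; see [De]. A relative version of the conjecture is studied in [Ag].

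For $\delta=1$, Hassett–Tschinkel, and Coskun–Starr when $n\ge3$, constructed families of sections of the expected dimension in infinitely many degrees [HT]. Their construction gives no control over the other components. Graber–Harris–Mazur–Starr [GHMS] showed that a section over a very general curve from a sufficiently large family forces the existence of a rationally connected subfamily. This excludes sections over such curves, but does not describe them when they exist.

Our main theorem covers all components in all degrees.

**Theorem 1.1.** *Let $n\ge2$ and $\delta\ge1$, and let $F$ be very general. Then $Y\to\mathbf P^1$ is smooth along every section, and the normal bundle $N$ of every section satisfies $H^1(N)=0$. Consequently:*

1. *For every $d$, the scheme $\mathrm{Sec}_d(F)$ is empty or smooth of pure dimension $n-\delta$.*
2. *If $\delta=n$, there are finitely many sections of each degree, and each has $N\cong\mathcal O(-1)^{\oplus n}$.*
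3. *The hypersurface $F=0$ over $\mathbf C(t)$ admits no nonconstant map from $\mathbf P^1$ defined over $\mathbf C(t)$.*

For $\delta=n$, let $r_d$ be the number of sections of degree $d$. Put $c_d=(ld)!/d!^{\,l}$ and
$$I_0=\sum_{d\ge0}c_dz^d,\qquad u=\frac1{I_0}\sum_{d>0}c_dz^d\sum_{i=d+1}^{ld}\frac li,\qquad v=\frac1{I_0}\sum_{d>0}c_dz^d\sum_{i=1}^{ld}\frac1i.$$
Thus $q=ze^u$ is the usual mirror map. Define numbers $K_d$ by
$$\sum_{d\ge0}K_dq^d=\frac{l^{\,n+1}e^{-nv}}{(1-l^lz)\,I_0^2}.\tag{1.1}$$

**Theorem 1.2.** *Suppose that, on a general hypersurface of degree $l$ in $\mathbf P^{n+1}$, the rational curves of degree at most $d$ sweep out a subset of codimension at least two. Then $r_d=K_d$.*

For the quintic, the hypothesis is just the finiteness assertion of the Clemens conjecture through degree $d$. No assumption on normal bundles or singularities is needed, and there is no multiple cover correction.

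Several ingredients have earlier sources. The study of invariant subvarieties of the universal hypersurface goes back to Clemens [Cl1] and Voisin [Vo]. The link between sections and rationally connected subfamilies is from [GHS] and [GHMS]. Pseudo-effective thresholds were used to control families of rational curves by Lehmann–Tanimoto [LT], and Lemma 2.2 adapts an argument of Kawamata [Kaw]. The localization in section 3.2 is the method of [Gi] and [LLY]. What we add is the equivariant analysis leading to Theorem 2.7.

## 2. Invariant Subvarieties

### 2.1. Preliminaries and notations

We work over $\mathbf C$. Let $E=\mathbf C^l$, with basis $e_0,\dots,e_{l-1}$, and let $G=GL(E)$. The space $P$ has homogeneous coordinate ring $S=\mathrm{Sym}(S^lE)$. Put
$$\nu=\dim P,\qquad j=\nu+1-n.$$
Morphisms to $P$ are denoted by $\pi$, and pull-backs of $H$ again by $H$. Thus
$$K_{W/P}-nH=K_W+jH.$$
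The universal hypersurface $\mathcal X\subset\mathbf P^{n+1}\times P$ is smooth, and $K_{\mathcal X/P}=H$.

We use the cone and contraction theorems and Kawamata–Viehweg vanishing [KM], together with the following results.

**(A)** A smooth projective variety which is not uniruled has pseudo-effective canonical class [BDPP]. Suppose $(W,\Delta)$ is a $\mathbf Q$-factorial klt pair, projective over a base, with $\Delta$ relatively big and $K_W+\Delta$ relatively pseudo-effective. Then a relative minimal model program ends in a $\mathbf Q$-factorial klt pair whose log canonical class is relatively nef [BCHM]. A connected group acting compatibly on $W$ and the base fixes every extremal ray, and so acts on every contraction and flip.

**(B)** A proper rationally connected variety over $\mathbf C(t)$ has a rational point, and the base of an MRC fibration is not uniruled [GHS]. Let $Z\to W$ be a dominant proper morphism with rationally connected generic fiber, where $W$ is klt. Then the fiber over any scheme point of $W$ contains a rationally connected subvariety defined over the residue field [HX, Theorem 1.2]. Hence $Z(\mathbf C(t))\to W(\mathbf C(t))$ is surjective.

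**(C)** A map $\sigma:\mathbf P^1\to W$ to a smooth variety is *free* if $\sigma^*T_W$ is globally generated. The general member of a dominant family of maps is free. A general deformation of a free map misses any given closed subset of codimension at least two [Ko, II.3.10 and II.3.7].

**(D)** A representation of $GL(E)$ is *polynomial* if all its weights have nonnegative entries. It is then a sum of Schur modules $S_\lambda E$. For a coordinate subspace $\Lambda\subset E$, let $U_\Lambda$ be the sum of those weight spaces of $U$ whose weights are supported on $\Lambda$. This operation is exact and takes $S_\lambda E$ to $S_\lambda\Lambda$. The latter vanishes if $\lambda$ has more than $\dim\Lambda$ rows. The remaining ones are irreducible and pairwise nonisomorphic.

By Pieri's rule, only diagrams with at most $i$ rows occur in $S_i$. This is also true for $S_i$ as a representation of $GL(E')$, where $E'=\langle e_1,\dots,e_{l-1}\rangle$, because $S_1$ is a sum of symmetric powers of $E'$. See [FH].

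### 2.2. The defect

**Definition 2.1.** *Let $T$ be an irreducible projective variety of dimension $s\ge1$ with a finite morphism to $P$, and let $\tilde T$ be its normalization. Its codimension and its defect are*
$$c(T)=\nu-s,\qquad e(T)=\nu+1+\frac{K_{\tilde T}\cdot H^{s-1}}{H^s}.$$

The preimage in $\tilde T$ of a general linear subspace of codimension $s-1$ is a smooth irreducible curve. Let $g$ be its genus and $m=H^s$ its degree. By adjunction,
$$e(T)=c(T)+2+\frac{2g-2}{m}.\tag{2.1}$$
In particular $c(T)\le e(T)$. If $T\to T'$ is a finite surjection over $P$, then $e(T')\le e(T)$ by the Hurwitz formula.

*Example.* A linear subspace of $P$ of codimension $c$ has defect $c$. The fibers of $\mathcal X\to\mathbf P^{n+1}$ are hyperplanes, of defect one.

**Lemma 2.2.** *Let $(W,\Delta)$ be a projective klt pair with a morphism $\pi:W\to P$. Suppose $K_W+\Delta$ is $\pi$-nef, and $K_W+\Delta+jH$ is not nef. Then there is a contraction $\varphi$ of an extremal ray of $W$ such that:*

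1. *$\pi$ is finite on each fiber of $\varphi$;*
2. *if $T$ is a component of maximal dimension of a positive-dimensional fiber, then $e(T)<n$.*

*Proof.* Since $H$ is nef, the cone theorem gives a $(K_W+\Delta)$-negative extremal ray on which $K_W+\Delta+jH$ is negative. No curve in this ray is contracted by $\pi$. Its contraction $\varphi$ therefore satisfies (1).

Let $T\subset\varphi^{-1}(y)$ be as in (2), of dimension $s$. Let $W_1\subset W$ be the preimage of a general linear subspace of codimension $s-1$. By Bertini's theorem, $(W_1,\Delta_1=\Delta|_{W_1})$ is klt. Its fiber over $y$ has dimension one and contains the irreducible curve $\Gamma=T\cap W_1$. Let $\tilde\Gamma$ be the normalization, of genus $g$. We claim that
$$2g-2\le(K_{W_1}+\Delta_1)\cdot\Gamma.\tag{2.2}$$

Suppose not. On the reduced fiber choose a line bundle $L$ which pulls back to $K_{\tilde\Gamma}$ and has large degree on all other curves. Since the fiber has dimension one, $L$ extends to $W_1$ over an étale neighborhood of $y$ [EGA, 21.9.12]. After shrinking this neighborhood, $L-K_{W_1}-\Delta_1$ is relatively ample and all fibers have dimension at most one. Then $R^1\varphi_*L=0$ by vanishing, and $R^1\varphi_*$ is right exact. Hence $H^1(\Gamma,L)=0$, and so $H^1(\tilde\Gamma,K_{\tilde\Gamma})=0$. This is false, proving (2.2).

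By adjunction, (2.2) gives
$$K_{\tilde T}\cdot H^{s-1}\le(K_W+\Delta)\cdot H^{s-1}\cdot T<-j\,H^s\cdot T.$$
Thus $e(T)<\nu+1-j=n$. $\square$

### 2.3. Invariant Fano subvarieties

**Proposition 2.3.** *Let $W$ be a smooth projective $G$-variety with an equivariant surjection to $P$. Suppose the components of the general fiber are not uniruled and have dimension $w\le n-1$. Suppose also that $K_W+jH$ is not pseudo-effective.*

*Then there are a klt projective $G$-variety $W'$ birational to $W$ over $P$, a parabolic subgroup $Q\subset G$, and a $Q$-stable subvariety $T\subset W'$ finite over $P$, with these properties:*

1. *$e(T)<n$;*
2. *$\tilde T$ is klt and $-K_{\tilde T}\equiv(\nu+1-e(T))H$;*
3. *either $Q=G$, or $Q$ is the stabilizer of a line or hyperplane in $E$ and $c(T)\ge2$.*

*Proof.* Choose a small general ample $\mathbf Q$-divisor $\Delta$, so that $(W,\Delta)$ is klt and $K_W+\Delta+jH$ is still not pseudo-effective. By (A) there is a minimal model $(W',\Delta')$ over $P$, on which $G$ acts. On a common resolution, the pull-back of $K_W+\Delta$ exceeds that of $K_{W'}+\Delta'$ by an effective divisor. Hence $K_{W'}+\Delta'+jH$ is not nef.

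Let $\varphi$ be the contraction of $W'$ given by Lemma 2.2. The points with positive-dimensional fiber form a nonempty projective $G$-stable set. Choose a closed orbit $Gy=G/Q$ in this set, and a component $T_1$ of maximal dimension of $\varphi^{-1}(y)$. As $Q$ is parabolic, it is connected and preserves $T_1$. We have $e(T_1)<n$, so $c(T_1)\le n-1$. Fibers over distinct points are disjoint, and therefore
$$\dim G/Q\le\dim W'-\dim T_1=w+c(T_1)\le2l-6.\tag{2.3}$$
Apart from a point, $\mathbf P^{l-1}$ and its dual, every flag variety of $G$ has dimension at least $2l-4$. So $Q$ is one of the groups in (3). If $Q\ne G$, then (2.3) also gives $c(T_1)\ge n+1-w\ge2$.

Among the irreducible $Q$-stable subvarieties of $T_1$ of positive dimension and defect less than $n$, choose $T$ of least dimension. It satisfies (1) and (3).

To prove (2), take a $Q$-equivariant resolution of $T$ and run the minimal model program over $\tilde T$. We obtain a klt variety $T^\natural$ whose canonical class is $\pi$-nef. Since $e(T)<n$, the class $K_{T^\natural}+jH$ is negative on $H^{\dim T-1}$. Lemma 2.2 thus gives a contraction $\varphi'$ of $T^\natural$.

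Suppose $\varphi'$ is not constant. Choose a closed $Q$-orbit of points with positive-dimensional fiber, and a component $T'$ of maximal dimension of one such fiber. Then $\dim T'<\dim T$ and $e(T')<n$. The orbit has dimension at most
$$\dim T-\dim T'\le c(T')\le l-3.$$
But a projective homogeneous space of $Q$ is a flag variety of $SL_{l-1}$ or $SL_l$, so it is a point or has dimension at least $l-2$. The orbit is therefore a point, and $T'$ is $Q$-stable. Its image in $T$ has defect less than $n$, contrary to the choice of $T$.

So $\varphi'$ is constant. Then $T^\natural$ has Picard number one and is finite over $P$. In particular $T^\natural=\tilde T$, and (2) follows. $\square$

### 2.4. Young diagrams with few rows

In this subsection $T$ is a klt projective variety, finite over $P$, with
$$-K_T\equiv(\nu+1-e)H,\qquad e=e(T)<n.$$
Write $s=\dim T$ and $c=c(T)$. The ring
$$A=\bigoplus_{i\ge0}H^0(T,iH)$$
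is a normal domain and a finite $S$-module.

By vanishing and duality, $H^p(T,iH)=0$ for $0<p<s$ and all $i$. Also $H^s(T,iH)=0$ for $i\ge-j$. Hence $A$ is a Cohen–Macaulay $S$-module of regularity at most $s-j=n-1-c$. In particular:
$$A\text{ has generators in degrees}\le n-1-c\text{ and relations in degrees}\le n-c.\tag{2.4}$$

Suppose $GL(E')$ or $GL(E)$ acts on $T$ compatibly with $\pi$. Then $A$ is a polynomial representation. Indeed, a nonzero weight vector satisfies a monic equation over $S$ which is homogeneous for the weight grading. Since $A$ is a domain, a positive multiple of its weight is a weight of $S$.

**Lemma 2.4.** *If $GL(E')$ acts on $T$ compatibly with $\pi$, then $\pi(T)$ is either $P$ or the hyperplane of forms vanishing at $e_0$.*

*Proof.* That hyperplane has equation $e_0^l\in S_1$. Put $R=S/(e_0^l)$ if it contains $\pi(T)$, and $R=S$ otherwise. We must show that $R\to A$ is injective. Put $k=n-c\ge1$, and let $\Lambda\subset E'$ be a coordinate subspace of dimension $k$. All weights in this proof refer to $GL(E')$.

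*First we show that $R_\Lambda\to A_\Lambda$ is injective.* Otherwise, let $\theta$ be a nonzero homogeneous element of least degree in the kernel. Let $C\subset\mathrm{Spec}\,R$ be the cone over $\pi(T)$. At a smooth point $y\in C$, the conormal space $\mathcal N_y\subset R_1$ has dimension at most $c$. By minimality, $d\theta$ is nonzero at a general point of $C$, so $\mathcal N_y$ meets $(R_1)_\Lambda$ nontrivially. This condition is closed in $y$, and $C$ is $GL(E')$-stable. It follows that
$$\mathcal N_y\cap(R_1)_{\Lambda'}\ne0$$
for every smooth point $y$ and every coordinate subspace $\Lambda'\subset E'$ of dimension $k$.

Take $y$ general. If $R=S$, then $e_0^l\notin\mathcal N_y$, because the conormal vectors of a cone at $y$ vanish on $y$. Order the monomials which form a basis of $R_1$, with $e_0^l$ least if it is present. The nonzero elements of $\mathcal N_y$ have at most $c$ distinct leading monomials, and none of these is $e_0^l$. From each, select a variable $e_i$ with $i\ge1$. At least $l-1-c>k$ of the variables $e_1,\dots,e_{l-1}$ are not selected. If $\Lambda'$ is spanned by $k$ of them, then $\mathcal N_y\cap(R_1)_{\Lambda'}=0$, a contradiction.

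*Next we extend the trace.* The domain $A_\Lambda$ is finite over the polynomial ring $R_\Lambda$. The normalized field trace is an $R_\Lambda$-linear, graded, $GL(\Lambda)$-equivariant map
$$\tau:A_\Lambda\to R_\Lambda,\qquad\tau(1)=1.$$
By (2.4) there is an equivariant presentation
$$U'\otimes R\to U\otimes R\to A\to0,$$
where $U,U'$ are graded polynomial representations in degrees at most $k$. For $i\le k$, the representation $R_i$ involves only diagrams with at most $k$ rows. By (D), the restriction
$$\mathrm{Hom}_{GL(E')}(V,R_i)\to\mathrm{Hom}_{GL(\Lambda)}(V_\Lambda,(R_i)_\Lambda)$$
is therefore bijective for every polynomial representation $V$.

By surjectivity, the map $U_\Lambda\to R_\Lambda$ induced by $\tau$ extends to $U\to R$. The resulting map $U\otimes R\to R$ kills $U'_\Lambda$. By injectivity, it kills $U'$. We obtain an $R$-linear map $A\to R$ sending $1$ to $1$. Hence $R\to A$ is injective. $\square$

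The next form is a modification of the classical example $\sum t^ix_i^l$, which shows that Tsen's theorem is sharp.

**Lemma 2.5.** *There is a form $\Phi$ of degree $l$ over $\mathbf C(t)$ which has no nontrivial zero, and on which every homogeneous $SL(E)$-invariant of degree strictly between $0$ and $2l$ vanishes.*

*Proof.* Put
$$\Phi=\sum_{i=0}^{l-1}t^ix_i^l+b\,t\,(x_0x_2)^{l/2},$$
where $b\in\mathbf C$ and the last term is omitted if $l$ is odd. For a nonzero vector $x$ over $\mathbf C(t)$, the nonzero terms $t^ix_i^l$ have distinct orders at $t=0$. The last term, if nonzero, has order equal to the mean of the orders for $i=0$ and $i=2$. There is thus a unique term of least order, and $\Phi(x)\ne0$.

An invariant of degree $D$ has weight $(D,\dots,D)$. Restrict it to the forms
$$\phi(x_0,x_2)+\sum_{i\ne0,2}a_ix_i^l.$$
By weights, the restriction is zero unless $l$ divides $D$. For $D=l$ it equals $J(\phi)\prod a_i$, where $J$ is a quadratic invariant of binary forms of degree $l$.

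If $l$ is odd, then $J=0$. If $l$ is even, there is one such invariant up to scale, and it is a nondegenerate quadratic form. Its value on $x_0^l+bt(x_0x_2)^{l/2}+t^2x_2^l$ is proportional to $t^2(1-\gamma b^2)$ for a constant $\gamma\ne0$. Choose $b$ with $\gamma b^2=1$. $\square$

**Lemma 2.6.** *If $G$ acts on $T$ compatibly with $\pi$, then the point $[\Phi]\in P(\mathbf C(t))$ lifts to $T(\mathbf C(t))$.*

*Proof.* No hyperplane of $P$ is $G$-stable, so $c=0$ by Lemma 2.4. Being Cohen–Macaulay, $A$ is then free over $S$, say of rank $m$. Write
$$A=S\oplus(U\otimes S),$$
where the second summand is the kernel of the trace and $U$ is a graded representation. Let $u_1,\dots,u_{m-1}$ be a homogeneous basis of $U$, of degrees $d_a$. By (2.4), $1\le d_a\le n-1$.

*We claim that every weight of $U$ has all entries positive.* Let $\Lambda\subset E$ be a coordinate hyperplane. The ring $A_\Lambda$ is the ring of invariants of a one-parameter subgroup, hence a normal domain. Since $S$ is a polynomial ring over $S_\Lambda$, the ring
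$$A'=A_\Lambda\otimes_{S_\Lambda}S=S\oplus(U_\Lambda\otimes S)\subset A$$
is also normal. It is thus the integral closure of $S$ in a field between $\mathrm{Frac}\,S$ and $\mathrm{Frac}\,A$.

There are finitely many such fields, and $G$ has no proper subgroup of finite index. So $G$ preserves $A'$. The discriminant of $A'$ over $S$ is therefore a semi-invariant of $G$, and its weight has equal entries. It lies in $S_\Lambda$, so one entry is zero. Hence the discriminant is constant. Its degree is twice the sum of the degrees of a basis of $U_\Lambda$, so $U_\Lambda=0$. This proves the claim.

The trace pairing $U\otimes U\to S$ is equivariant. By the claim, its image contains only diagrams with $l$ rows. Hence
$$\mathrm{Tr}(u_au_b)=0\quad\text{whenever }d_a+d_b<l.$$
The determinant of this pairing is nonzero. So there is a permutation $\rho$ with $d_a+d_{\rho(a)}\ge l$ for all $a$, and
$$2\sum d_a\ge l(m-1).$$

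On the other hand, the preimage of a general line in $P$ is a curve of genus $g$ whose structure sheaf has direct image $\mathcal O\oplus\bigoplus\mathcal O(-d_a)$. Thus $1-g=m-\sum d_a$. By (2.1),
$$2\sum d_a=me<m(l-2).$$
Together the two inequalities give $2m<l$. So $\dim U<l$, and $SL(E)$ acts trivially on $U$.

Each $\mathrm{Tr}(u_au_b)$ is now an invariant of positive degree at most $2n-2<2l$. By Lemma 2.5 it vanishes at $\Phi$. The trace form of the fiber algebra of $A$ at $\Phi$ therefore has rank one. In characteristic zero, this rank is the number of geometric points of the fiber. The fiber thus has a single geometric point, which is necessarily rational over $\mathbf C(t)$. $\square$

### 2.5. The positivity theorem

Let $Z\subsetneq\mathcal X$ be an irreducible closed $G$-stable subvariety dominating $P$. Let $Z\dashrightarrow W$ be its relative MRC fibration over $P$ [Ko, IV.5]. The very general fibers are canonically defined, so $G$ preserves the closure of their locus in the Chow variety. Taking an equivariant resolution of this closure, we may assume that $W$ is a smooth projective $G$-variety over $P$. The components of its general fiber over $P$ have dimension $w\le n-1$, and by (B) they are not uniruled.

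**Theorem 2.7.** *The class $K_{W/P}-nH$ is pseudo-effective.*

*Proof.* Suppose not, and take $W'$, $Q$ and $T$ from Proposition 2.3. After conjugation, $Q$ contains $GL(E')$. Lemma 2.4, applied to $\tilde T$, gives $c(T)\le1$. Hence $Q=G$ by part (3) of the proposition.

By Lemma 2.6, $[\Phi]$ lifts to a $\mathbf C(t)$-point of $\tilde T$, and so of $W'$. Apply (B) to the projection from the graph of $Z\dashrightarrow W'$. The point lifts to the graph, and so to $Z\subset\mathcal X$. This is a zero of $\Phi$ over $\mathbf C(t)$, contrary to Lemma 2.5. $\square$

The assumption $Z\ne\mathcal X$ is necessary, since $K_{\mathcal X/P}=H$.

## 3. Applications

### 3.1. Unobstructedness

Fix $d\ge0$ and $\delta\ge1$. Let $B$ be the smooth irreducible variety of maps $f:\mathbf P^1\to P$ of degree $\delta$. Let $\mathcal M$ be the scheme of maps $\sigma:\mathbf P^1\to\mathcal X$ of degree $d$ over $\mathbf P^{n+1}$ and degree $\delta$ over $P$. A general $F$ defines a point $f\in B$, and $\mathrm{Sec}_d(F)$ is the fiber of $\mathcal M\to B$ over $f$.

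Call $\sigma$ *regular* if it is free and the map
$$H^0(\sigma^*T_{\mathcal X})\to H^0(f^*T_P),\qquad f=\pi\sigma,$$
is surjective. The regular maps form a $G$-stable open subset of $\mathcal M$.

**Theorem 3.1.** *For general $f\in B$, every map $\sigma\in\mathcal M$ over $f$ is regular.*

*Proof.* Otherwise some irreducible component $\mathcal B$ of the non-regular locus, taken reduced, dominates $B$. It is $G$-stable because $G$ is connected. Let $Z$ be the closure of the union of the images of its members. Then $Z$ is irreducible and $G$-stable, and it dominates $P$.

Suppose $Z=\mathcal X$. By (C), the general member of $\mathcal B$ is free. By generic smoothness, the differential of $\mathcal B\to B$ at that member is surjective. So that member is regular, a contradiction.

Suppose $Z\ne\mathcal X$, and let $W$ be as in Theorem 2.7. A general member of $\mathcal B$ induces a map $\sigma':\mathbf P^1\to W$ over $f$. These maps dominate $W$, so the general one is free. By generic smoothness again, $H^0(\sigma'^*T_W)\to H^0(f^*T_P)$ is surjective. Comparing dimensions, we get
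$$-K_W\cdot\sigma'+\nu+w\ \ge\ (\nu+1)\delta+\nu,$$
that is,
$$K_{W/P}\cdot\sigma'\le w\le n-1.$$
But a pseudo-effective class is nonnegative on the members of a dominant family of curves. So Theorem 2.7 gives $K_{W/P}\cdot\sigma'\ge n\delta\ge n$, a contradiction. $\square$

*Proof of Theorem 1.1.* For very general $F$, Theorem 3.1 applies to all $d$ at once. Let $\sigma$ be a section. Since $f^*T_P$ is globally generated, regularity implies that $d\pi$ is surjective along $\sigma$. Thus $Y\to\mathbf P^1$ is smooth along $\sigma$, and there is an exact sequence
$$0\to N\to\sigma^*T_{\mathcal X}\to f^*T_P\to0.$$
Regularity now gives $H^1(N)=0$.

The bundle $N$ has rank $n$ and degree $-\delta$, so $\mathrm{Sec}_d(F)$ is smooth of dimension $\chi(N)=n-\delta$. Each summand of $N$ has degree at least $-1$. If $\delta=n$, they must all have degree $-1$. This proves (1) and (2).

For (3), suppose there were such a map. Evaluate it at the points of $\mathbf P^1(\mathbf C(t))$ given by polynomials of degree at most $n$. We obtain a family of sections of bounded degree and of dimension $n+1$, contrary to (1). $\square$

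**Corollary 3.2.** *Let $\delta=n$, and let $\mathcal R\subset\mathcal X$ be closed of codimension at least two. For very general $F$, no section meets $\mathcal R$.*

*Proof.* For each $d$, the regular locus of $\mathcal M$ is étale over $B$. By (C), the regular maps meeting $\mathcal R$ form a nowhere dense closed subset of it. This subset cannot dominate $B$. $\square$

### 3.2. The mirror formula

Let $\delta=n$, and let
$$M_d=\overline{\mathcal M}_{0,0}\big(\mathbf P^1\times\mathbf P^{n+1},(1,d)\big)$$
be the nonlinear sigma model. Let $V_d\to M_d$ be the bundle whose fiber at a stable map is the space of sections of the pull-back of $\mathcal O(n,l)$. Both $\dim M_d$ and $\mathrm{rank}\,V_d$ equal $ld+n+1$.

**Lemma 3.3.** *Under the hypothesis of Theorem 1.2, $r_d=\int_{M_d}c_{\mathrm{top}}(V_d)$.*

*Proof.* Let $\mathcal R\subset\mathcal X$ be the union of the rational curves of degree at most $d$ in the fibers of $\pi$. It is closed. By hypothesis, its components which dominate $P$ have codimension at least two.

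A divisorial component of $\mathcal R$ would therefore be a component of the preimage of a divisor in $P$. But the general member of a divisor in $P$ is smooth or has a single node. Such a hypersurface is irreducible, with canonical singularities and trivial canonical class, so it is not uniruled. Thus $\mathcal R$ has codimension at least two.

The form $F$ defines a section of $V_d$ whose zeros are the stable maps to $Y$. Such a map consists of a section of degree at most $d$, with nonconstant vertical trees attached. A tree can be attached only at a point over $\mathcal R$, so by Corollary 3.2 there are none. The zero scheme is therefore $\mathrm{Sec}_d(F)$. By Theorem 1.1 it consists of $r_d$ reduced points, and these have no automorphisms. $\square$

**Lemma 3.4.** *For every $d$, $\int_{M_d}c_{\mathrm{top}}(V_d)=K_d$.*

*Proof.* Let $h$ be the hyperplane class of $\mathbf P^{n+1}$. On $\overline{\mathcal M}_{0,1}(\mathbf P^{n+1},d)$, let $\psi$ be the cotangent class. Let $U'_d$ be the bundle of sections of the pull-back of $\mathcal O(l)$ which vanish at the marked point. Write $c_\lambda$ for the product of $\lambda+x$ over the Chern roots $x$. Put
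$$J(q,\alpha,\lambda)=1+\sum_{d>0}q^d\,ev_*\frac{c_\lambda(U'_d)}{\alpha(\alpha-\psi)},\qquad I(z,\alpha,\lambda)=\sum_{d\ge0}z^d\frac{\prod_{i=1}^{ld}(lh+\lambda+i\alpha)}{\prod_{i=1}^d(h+i\alpha)^l}.$$
The mirror theorem for the total Chern class ([Gi], [CG, Theorem 2]; compare [LLY, §3.7]) states that
$$I(z,\alpha,\lambda)=I_0\,e^{(uh+v\lambda)/\alpha}J(q,\alpha,\lambda),\qquad q=ze^u.\tag{3.1}$$

Let $\mathbf C^*$ act on $\mathbf P^1$ with tangent weight $\alpha$ at $0$. Linearize $\mathcal O(n)$ with weight $\lambda$ at $0$, and hence $\lambda-n\alpha$ at $\infty$. A fixed stable map is a constant section, with trees of degrees $r$ and $d-r$ over $0$ and $\infty$. On such a fixed locus, $V_d$ is an extension of $H^0(\mathcal O(n))\otimes\mathcal O(l)$ by $U'_r\oplus U'_{d-r}$, where the two summands carry weights $\lambda$ and $\lambda-n\alpha$. The trees contribute the factors $\alpha(\alpha-\psi)$ and $-\alpha(-\alpha-\psi)$ to the normal bundle. Localization gives
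$$\sum_dq^d\int_{M_d}c_{\mathrm{top}}(V_d)=\int_{\mathbf P^{n+1}}\prod_{i=0}^n(lh+\lambda-i\alpha)\;J(q,\alpha,\lambda)\,J(q,-\alpha,\lambda-n\alpha).\tag{3.2}$$

Replace both factors $J$ by the corresponding $I$. By (3.1), this multiplies the right side of (3.2) by $I_0^2e^{nv}$. In the new expression, the term of degrees $(r,d-r)$ is, upon substituting $\kappa=h+r\alpha$,
$$z^d\ \mathrm{Res}_{\kappa=r\alpha}\frac{\prod_{i=0}^{ld+n}(l\kappa+\lambda-i\alpha)}{\prod_{i=0}^d(\kappa-i\alpha)^l}\,d\kappa.$$
The numerator has degree one less than the denominator. So the sum of the residues over $r$ is the leading coefficient $l^{\,ld+n+1}$. Summing over $d$, we find
$$I_0^2e^{nv}\sum_dq^d\int_{M_d}c_{\mathrm{top}}(V_d)=\frac{l^{\,n+1}}{1-l^lz}.$$
Comparison with (1.1) finishes the proof. $\square$

Lemmas 3.3 and 3.4 prove Theorem 1.2.

### 3.3. Two examples

*The quintic.* Let $n=3$. For $\delta=1,2,3$, the nonempty schemes $\mathrm{Sec}_d(F)$ are respectively smooth surfaces, smooth curves and reduced finite sets. A general quintic contains finitely many rational curves of degree at most 11, singular ones included [JK], [Co]. We obtain:

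**Corollary 3.5.** *A very general quintic form in five variables, with cubic polynomials in $t$ as coefficients, has finitely many zeros of each degree $d$ in $\mathbf P^4(\mathbf C(t))$. For $d\le11$ their number is the coefficient of $q^d$ in*
$$\frac{625\,e^{-3v}}{(1-5^5z)\,I_0^2}.$$
*If the finiteness assertion of the Clemens conjecture holds, the same formula is valid for all $d$.*

*The quartic.* Let $n=\delta=2$. Then $Y$ is a Calabi–Yau threefold fibered in quartic surfaces, and every section has normal bundle $\mathcal O(-1)\oplus\mathcal O(-1)$. Every curve on a very general quartic surface has degree divisible by four, so Theorem 1.2 applies for $d\le3$.

Expanding (1.1) gives the first counts:

| $d$ | $r_d$ for $n=2$ | $r_d$ for $n=3$ |
|---|---:|---:|
| 0 | 64 | 625 |
| 1 | 6912 | 1289375 |
| 2 | 742784 | 2695057500 |

### 3.4. Concluding remarks

Theorem 2.7 makes no reference to $\delta$. The assumption $\delta\ge1$ enters only in the last inequality of the proof of Theorem 3.1. For $\delta=0$ the curves are contracted both in $P$ and in $W$, and the positivity of $K_{W/P}$ gives no information about them. This is why our method stops short of the original Clemens conjecture.

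On the other hand, Theorem 1.1 holds whether or not the fibers contain moving rational curves. Such curves matter only in Lemma 3.3, where a divisor swept out by them would allow vertical trees to attach to the sections. For the quintic, this is the one remaining obstacle to reading (1.1) as a count of actual curves in every degree.

## References

[Ag] R. Aguilar, *The relative Clemens conjectures for ½-log Calabi–Yau threefolds*, arXiv:2601.11813.

[BCHM] C. Birkar, P. Cascini, C. Hacon and J. McKernan, *Existence of minimal models for varieties of log general type*, J. Amer. Math. Soc. 23 (2010).

[BDPP] S. Boucksom, J.-P. Demailly, M. Păun and T. Peternell, *The pseudo-effective cone of a compact Kähler manifold and varieties of negative Kodaira dimension*, J. Algebraic Geom. 22 (2013).

[CDGP] P. Candelas, X. de la Ossa, P. Green and L. Parkes, *A pair of Calabi–Yau manifolds as an exactly soluble superconformal theory*, Nucl. Phys. B359 (1991).

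[CG] T. Coates and A. Givental, *Quantum Riemann–Roch, Lefschetz and Serre*, Ann. of Math. 165 (2007).

[Cl1] H. Clemens, *Curves on generic hypersurfaces*, Ann. Sci. École Norm. Sup. 19 (1986).

[Cl2] H. Clemens, *Curves on higher-dimensional complex projective manifolds*, Proc. ICM Berkeley 1986.

[Co] E. Cotterill, *Rational curves of degree 10 on a general quintic threefold*, arXiv:math/0412002; *Rational curves of degree 11 on a general quintic threefold*, arXiv:0711.2758.

[De] T. Dedieu, *Enumerative geometry of K3 surfaces*, arXiv:2603.11136.

[EGA] A. Grothendieck, *Éléments de géométrie algébrique IV, quatrième partie*, Publ. Math. IHÉS 32 (1967).

[FH] W. Fulton and J. Harris, *Representation Theory: A First Course*, Springer, 1991.

[GHMS] T. Graber, J. Harris, B. Mazur and J. Starr, *Rational connectivity and sections of families over curves*, Ann. Sci. École Norm. Sup. 38 (2005).

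[GHS] T. Graber, J. Harris and J. Starr, *Families of rationally connected varieties*, J. Amer. Math. Soc. 16 (2003).

[Gi] A. Givental, *Equivariant Gromov–Witten invariants*, Internat. Math. Res. Notices (1996).

[HT] B. Hassett and Y. Tschinkel, *Potential density of rational points for K3 surfaces over function fields*, Amer. J. Math. 130 (2008).

[HX] A. Hogadi and C. Xu, *Degenerations of rationally connected varieties*, Trans. Amer. Math. Soc. 361 (2009).

[JK] T. Johnsen and S. Kleiman, *Rational curves of degree at most 9 on a general quintic threefold*, Comm. Algebra 24 (1996).

[Ka] S. Katz, *On the finiteness of rational curves on quintic threefolds*, Compositio Math. 60 (1986).

[Kaw] Y. Kawamata, *On the length of an extremal rational curve*, Invent. Math. 105 (1991).

[KM] J. Kollár and S. Mori, *Birational Geometry of Algebraic Varieties*, Cambridge University Press, 1998.

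[Ko] J. Kollár, *Rational Curves on Algebraic Varieties*, Springer, 1996.

[LLY] B. Lian, K. Liu and S.-T. Yau, *Mirror principle I*, Asian J. Math. 1 (1997).

[LT] B. Lehmann and S. Tanimoto, *Geometric Manin's conjecture and rational curves*, Compositio Math. 155 (2019).

[Vo] C. Voisin, *On a conjecture of Clemens on rational curves on hypersurfaces*, J. Differential Geom. 44 (1996).
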